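\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\Sph{\mathbb{S}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bga{\boldsymbol{\gamma}}
\newcommand\bchi{\boldsymbol{\chi}}
\newcommand\Gl{\overline{\mathbf{Gl}}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fT{\mathfrak{T}}
\newcommand\sC{\mathcal{C}}
\newcommand\sD{\mathcal{D}}
\newcommand\sE{\mathcal{E}}
\newcommand\sF{\mathcal{F}}
\newcommand\sM{\mathcal{M}}
\newcommand\sN{\mathcal{N}}
\newcommand\sO{\mathcal{O}}
\newcommand\sP{\mathcal{P}}
\newcommand\sQ{\mathcal{Q}}
\newcommand\sU{\mathcal{U}}
\newcommand\sV{\mathcal{V}}
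\newcommand\sX{\mathcal{X}}
\newcommand\sfR{\mathsf{R}}
\newcommand\sff{\mathsf{f}}
\newcommand\sfs{\mathsf{s}}
\newcommand\eps{\varepsilon}
\newcommand\cov{\nabla}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\PU{PU}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Ran{Ran}
\DeclareMathOperator\Cut{cut}
\DeclareMathOperator\Fill{fill}

\begin{document}
\title[Gluing maps for PU(2) monopoles]{PU(2) monopoles: continuity, embedding, and surjectivity of gluing maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feehan and Leness constructed gluing and obstruction maps for $\PU(2)$ monopoles, and asked that such maps be continuous on the Uhlenbeck closure of the gluing data, be embeddings, and account for all nearby monopoles. We construct maps with all three properties. The theorem holds at every level and along every stratum of the symmetric product, for any metric and any compact circle-invariant set of background monopoles. In particular it applies to Seiberg--Witten moduli spaces of any dimension. The gluing maps of the different strata are charts on a single thickened moduli space, which carries a single obstruction section.
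\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To compare Donaldson and Seiberg--Witten invariants by means of $\PU(2)$ monopoles, one needs a model for the compactified moduli space near its lower levels. Theorem 1.1 of Feehan and Leness \cite{FL3} supplies a gluing map which sends the zeros of an obstruction section to monopoles. In \cite[\S 1.5.1]{FL3} they list three further properties which a model must have: continuity under Uhlenbeck limits, the embedding property, and surjectivity. In this article we prove a gluing theorem which includes them.

\subsection{Statement of results}
Let $(X,g)$ be a closed, connected, oriented, smooth Riemannian four-manifold with a spin$^c$ structure $(\rho,W^+,W^-)$. Let $E$ be a Hermitian rank-two bundle with a fixed connection on $\det E$, and put $\ft=(\rho,W^+,W^-,E)$, $\fg_E=\mathfrak{su}(E)$ and $V^\pm=W^\pm\otimes E$. Let $E_j$ have the same determinant as $E$ and $c_2(E_j)=c_2(E)-j$, and define $\ft_j$ accordingly. The $\PU(2)$ monopole equations are
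\begin{equation}\label{eq:PT}
\fS(A,\Phi)=\bigl(F_A^+-\tau\rho^{-1}(\Phi\otimes\Phi^*)_{00},\ \sD_A\Phi\bigr)=0,
\qquad \sD_A=D_A+\rho(\vartheta).
\end{equation}
The parameters $g,\tau,\vartheta$ are smooth and need not be generic. As in the compactness theory \cite{FL1}, we take $\tau$ close enough to the identity that, for some $c>0$,
\begin{equation}\label{eq:positive}
\operatorname{Re}\bigl\langle\rho\tau\rho^{-1}(\Phi\otimes\Phi^*)_{00}\Phi,\Phi\bigr\rangle\ge c|\Phi|^4 .
\end{equation}
Let $M(\ft)$ be the space of solutions modulo determinant-one gauge transformations. The circle acts on it by multiplying $\Phi$. The space of ideal monopoles is $IM(\ft)=\bigsqcup_j M(\ft_j)\times\Sym^j(X)$, with the Uhlenbeck topology, and $j$ is called the \emph{level}. The closure $\bar M(\ft)$ of $M(\ft)$ in this space is compact \cite{FL1}.

Given a smooth function $\Upsilon\ge0$ on $X$, consider
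\[
\Delta_A=\cov_A^*\cov_A+\Upsilon\quad\text{on}\quad(\Lambda^+\otimes\fg_E)\oplus V^+ .
\]
For $\mu>0$, let $\Pi_A$ be the $L^2$ projection onto its eigenspaces with eigenvalue less than $\mu$. We call $(A,\Phi)$ an \emph{extended monopole} if $\mu$ is not an eigenvalue of $\Delta_A$ and
\begin{equation}\label{eq:extended}
\fS(A,\Phi)\in\Xi_A:=\{(v,\psi):(v,\sD_A^*\psi)\in\Ran\Pi_A\}.
\end{equation}
This condition makes sense at every level and involves no gluing data. On ideal extended monopoles, $\bchi=\fS$ is a section of the family of vector spaces $\Xi$.

For a stratum $\Sigma\subset\Sym^\ell(X)$ and a set $\sU$ of pairs on $E_\ell$, let $\Gl(\sU,\Sigma)\to\sU\times\Sigma$ be the Uhlenbeck closure of the bundle of gluing data of \cite{FL3}. Its fibers are products of cones of framed, mass-centered, ideal instantons on $S^4$, and the vertices form a copy of $\sU\times\Sigma$. See \S\ref{subsec:data} for the definition and for the meaning of smoothness at pairs with stabilizers.

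\begin{thm}\label{thm:main}
Let $\ell\ge1$ and let $K\subset M(\ft_\ell)$ be compact and $S^1$-invariant. Then there are $\Upsilon$, $\mu$, and an $S^1$-invariant open neighborhood $\bar\sV$ of $K\times\Sym^\ell(X)$ in the space of ideal extended monopoles, with the following properties.
\begin{enumerate}
\item \emph{Thickened moduli space.} Level $\ell$ of $\bar\sV$ has the form $\sU\times\Sym^\ell(X)$. Every stratum of $\bar\sV$ is cut out transversely by \eqref{eq:extended}.
\item \emph{Obstruction section.} Over level $j$, $\Xi$ is a smooth $S^1$-equivariant vector bundle of real rank $r+2(\ell-j)$, where $r$ is its rank over $\sU$. The section $\bchi$ is equivariant and smooth on each stratum, and $\|\bchi\|_{L^2}$ is continuous on $\bar\sV$. At a zero of $\bchi$, the derivatives of $\bchi$ and $\fS$ have isomorphic cokernels.
\item \emph{Continuity and embedding.} For every stratum $\Sigma\subset\Sym^\ell(X)$ there are an $S^1$-invariant open neighborhood $\sO_\Sigma$ of $\sU\times\Sigma$ in $\Gl(\sU,\Sigma)$ and an $S^1$-equivariant map
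\[
\bga_\Sigma:\sO_\Sigma\to\bar\sV
\]
which is a homeomorphism onto an open subset. It is the identity on $\sU\times\Sigma$, preserves levels, and maps each stratum diffeomorphically onto an open subset of a stratum.
\item \emph{Surjectivity.} The images of the maps $\bga_\Sigma$ cover $\bar\sV$. Each $\bga_\Sigma$ maps the zero set of $\bchi\circ\bga_\Sigma$ homeomorphically onto an open neighborhood of $K\times\Sigma$ in $IM(\ft)$.
\end{enumerate}
\end{thm}

The set $K$ may contain reducible, zero-section, or obstructed monopoles. Taking $K$ to be a circle orbit and using compactness of $\bar M(\ft)\setminus M(\ft)$, we obtain:

\begin{cor}
Finitely many of the open sets $\bga_\Sigma((\bchi\circ\bga_\Sigma)^{-1}(0))$ cover all the lower levels of $\bar M(\ft)$.
\end{cor}

\begin{rmk}
The set $\sO_\Sigma$ contains all gluing data whose scales are less than some positive function on $\sU\times\Sigma$. After a fiberwise dilation one may take that function to be constant. Deleting the spinors from the proof gives the corresponding theorem for anti-self-dual connections.
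\end{rmk}

\subsection{Gluing theorems and Witten's conjecture}
Gluing for anti-self-dual connections is due to Taubes \cite{T82,T84,T89}, with other approaches by Donaldson (see \cite[\S 7.2]{DK}) and Mrowka \cite{Mr}. General statements appear in \cite[\S 3.4]{FrM}. Uhlenbeck continuity is treated in \cite{FLKM}, and Chen \cite{Ch} studies charts on the bubble-tree compactification. In \cite{FLc}, Feehan and Leness construct charts with all three properties for anti-self-dual connections with one bubble, whose shape stays near a fixed smooth instanton.

For $\PU(2)$ monopoles, the best general result we know is \cite[Theorem 1.1]{FL3}. The remaining properties are assumed in \cite[Hypothesis 7.8.1]{FL5}; see also \cite[\S 3]{FL7}. Under that hypothesis Feehan and Leness prove their cobordism formula and deduce Witten's conjecture. For projective surfaces there is an algebraic proof of the conjecture \cite{GNY}.

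We should say exactly how Theorem \ref{thm:main} relates to that hypothesis. We construct our own thickening and gluing maps, whereas the hypothesis concerns the particular maps of \cite{FL3} and the global splicing space of \cite{FL5}. We have not identified that space with $\bar\sV$, and we do not claim the cobordism formula or Witten's conjecture. Nor do we assert that every ideal monopole is a limit of smooth ones, which is why (4) is stated for $IM(\ft)$. Intersecting with $\bar M(\ft)$ gives open subsets of $\bar M(\ft)$.

\subsection{The technical difficulties}
There are three.

The first is that the Bochner formula for $\sD_A\sD_A^*$ contains $F_A^-$, which concentrates \cite[Problem 1.4]{FL3}. Equation \eqref{eq:extended} involves only $\sD_A^*\sD_A\Phi$, so we need no uniform estimate for negative spinors.

The second is spectral flow, which can prevent one eigenvalue cutoff from serving for all of $K$ \cite[Problem 1.5]{FL3}. A potential $\Upsilon$ with deep narrow wells, a familiar device in semiclassical analysis, opens a gap over all of $K$. We then treat the low eigensections as additional unknown fields. This turns \eqref{eq:extended} into a local system with finitely many parameters and integral constraints. Intrinsic extended equations of this general kind were proposed in \cite{Do,FrM}; the difficulty of gluing for them is discussed in \cite[\S 9.2]{FL3}.

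The third is to prove injectivity and surjectivity uniformly as the instantons themselves degenerate. We convert the equations on $X$, by an exact bijection, into equations on a union of four-spheres with a nonlocal term supported away from the bubbles. We then turn off that term and follow the solutions by a flow. The flow is bijective because it can be run backwards. Splitting an equation into coupled pieces is a standard idea; compare \cite[\S 7.2]{DK}, \cite[\S\S 18--19]{KM}, \cite{HT}, and the excision homotopy of \cite{Ba}. The use of a flow is modeled on Thom's isotopy lemma \cite{Ma}, and its main estimate comes from Taubes \cite{T89}.

\subsection{Outline}
Section \ref{sec:prelim} introduces the class of systems we use. Section \ref{sec:estimates} contains the uniform estimates, and \S\ref{sec:isotopy} constructs the flow. In \S\ref{sec:gluing} we prove a gluing theorem for regular solutions of these systems. We choose $\Upsilon$ and $\mu$ in \S\ref{sec:eigen} and prove Theorem \ref{thm:main} in \S\ref{sec:extended}.

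\section{Preliminaries}\label{sec:prelim}

\subsection{Systems}
Let $Y$ be a closed, oriented Riemannian four-manifold. Fix a Euclidean bundle $S_1$ and a Hermitian bundle $S_2$ with metric connections. A \emph{configuration} $c=(A,\Psi)$ consists of a connection on $E$ with the fixed determinant and a section of $(\fg_E\otimes S_1)\oplus(E\otimes S_2)$. A \emph{system} is a map
\begin{equation}\label{eq:system}
\sE(c)=\bigl(F_A^+-P(\Psi),\ \cov_A^*\cov_A\Psi-B\cdot\cov_A\Psi-Q(\Psi)\bigr).
\end{equation}
Here $B$ is a smooth coefficient which does not act on $E$, and $P,Q$ are smooth, fiber-preserving, $\SU(2)$-equivariant maps. By equivariance $P(0)=0$ and $Q(0)=0$, and $\sE$ is defined on every $E_j$. The \emph{coefficients} of $\sE$ are the metric, the auxiliary connections, $B$, $P$ and $Q$. When the metric varies, we identify its $\Lambda^+$ with a fixed one by projection.

Fix $k\ge4$ and $0<\alpha<1$. Let $\sC$ denote configurations of class $C^{k,\alpha}$, with gauge transformations of class $C^{k+1,\alpha}$. Then $\sE$ maps $\sC$ smoothly to $\sF=C^{k-1,\alpha}\oplus C^{k-2,\alpha}$. We write $\sC^+$ and $\sF^+$ for the spaces with one more derivative.

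A solution is \emph{regular} if the linearized equations are surjective. With the Coulomb condition added, the linearization of $\sE$ is a compact perturbation of $(d_A^*+d_A^+)\oplus\cov_A^*\cov_A$. Its index therefore increases by $8$ when $c_2(E)$ increases by one. Near a regular solution, the solutions in a Coulomb slice form a finite-dimensional $C^\infty$ family. The same holds when the system has finitely many parameters.

\subsection{Ideal configurations}
An \emph{ideal configuration} of level $j$ is a configuration $c$ on $E_j$ together with $\by\in\Sym^j(Y)$. Its \emph{energy measure} and \emph{charge measure} are
\[
|F_A|^2+8\pi^2\sum_{y\in\by}\delta_y,\qquad
\nu_c=\frac{|F_A^-|^2-|F_A^+|^2}{8\pi^2}+\sum_{y\in\by}\delta_y .
\]
We often omit $\by$ from the notation. A sequence converges to $(c,\by)$ if the energy measures converge weakly and, after bundle isomorphisms, the configurations converge to $c$ in $C^{k,\alpha}_{\mathrm{loc}}(Y\setminus\by)$. This is the Uhlenbeck topology, and it is metrizable \cite[\S 4.4]{DK}. For solutions of \eqref{eq:system}, elliptic regularity upgrades the local convergence to $C^\infty$. The charge measures converge whenever $F^+$ is uniformly bounded. A \emph{stratum} is obtained by fixing the multiplicities of the ideal points.

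\subsection{Gluing data}\label{subsec:data}
Let $T$ be an oriented Euclidean four-space, $F$ a Hermitian plane, and $\kappa\ge1$. Let $Z_\kappa(T,F)$ be the space of ideal anti-self-dual $\SU(2)$ connections of total charge $\kappa$ on $T\cup\{\infty\}$ which have no ideal point at $\infty$, whose fiber at $\infty$ is identified with $F$, and which satisfy $\int_Ty\,d\nu=0$. Its vertex is $[\Theta,\kappa\cdot0]$, where $\Theta$ is the product connection. The scale is given by $\lambda^2=\kappa^{-1}\int_T|y|^2d\nu$. By the Chebychev inequality and Uhlenbeck compactness, the sets $\{\lambda<\lambda_0\}$ form a neighborhood basis of the vertex.

Let $\Sigma$ consist of the points $\bx=\sum_{i=1}^m\kappa_ix_i$ with distinct $x_i$, where $\sum\kappa_i=\ell$. Then $\Gl(\sU,\Sigma)$ is the space of gauge-equivalence classes of
\[
(b,\bx,I_1,\dots,I_m),\qquad [b]\in\sU,\quad \bx\in\Sigma,\quad I_i\in Z_{\kappa_i}(T_{x_i}X,E_\ell|_{x_i}).
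\]
Its top stratum is the bundle of gluing data in \cite[\S 3.1]{FL3}.

Pairs with $\Phi\not\equiv0$ have trivial stabilizer, and near them our strata are ordinary manifolds. In general a stratum is the quotient of a manifold of framed objects by a compact group. Smooth maps and vector bundles on it are then understood as smooth equivariant ones on the framed spaces.

We shall pass from local to global statements by the following standard fact.

\begin{lem}\label{lem:germ}
Let a continuous map of metrizable spaces be a local homeomorphism at each point of a subset $J$, and let it map $J$ homeomorphically onto its image. Then it maps an open neighborhood of $J$ homeomorphically onto an open set. If the data are equivariant under a compact group, the neighborhood can be chosen invariant.
\end{lem}

\begin{proof}
The inverse on the image of $J$ is a section of an \'etale space. It extends to a neighborhood \cite[II.3.3]{Go}, and the extension has open image. For the last assertion, intersect the translates of this image.
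\end{proof}

\subsection{Coulomb trivializations and sources}
Write $S^4=\RR^4\cup\{\infty\}$ and
\[
B_r=\{|y|\le r\},\qquad B_\infty=\{|y|\ge1\}\cup\{\infty\},\qquad\Omega=\{4\le|y|\le8\}.
\]
Fix an $\SO(4)$-invariant metric $g_0$ in the standard conformal class which is Euclidean on $B_{10}$. On $S^4$, the bundles $S_1$, $S_2$ and $\det E$ are products.

On each of $\Omega$, $B_\infty$ and $S^4$, a connection which is $C^{k,\alpha}$-close to a flat one has a \emph{Coulomb trivialization}. In it the connection form is small, is co-closed for $g_0$, and has no normal component on the boundary. By the implicit function theorem and the Neumann problem, this trivialization is unique up to a constant and depends smoothly on the connection.

Configurations on $S^4$ will be framed at $\infty$, and gauge transformations will fix the frame. If $c$ is nearly flat on $B_\infty$, let $\hat c$ be its restriction to $B_\infty$, written in the Coulomb trivialization which extends the frame. A \emph{source} is an element $\sigma$ of $\sF$, for the product bundle, which vanishes on $B_{3/2}$. We write $\sigma[c]$ for $\sigma$ transferred to the bundle of $c$ by the same trivialization. The same notation is used on a disjoint union $\Sph$ of $m$ spheres.

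\section{Uniform estimates and compactness}\label{sec:estimates}

\subsection{Global estimates}
Constants in this subsection are uniform over compact families of metrics, and depend on the connection only as indicated. Following Taubes, put
\[
\|f\|_\sharp=\sup_{y\in Y}\int_Y|f|\operatorname{dist}(y,\cdot)^{-2}.
\]
The H\"older, Kato, Sobolev and Hardy inequalities give
\begin{equation}\label{eq:basic}
\|f\|_\sharp\le C\|f\|_{L^3},\qquad \|s\|_{L^4}^2+\bigl\||s|^2\bigr\|_\sharp\le C\|s\|_{L^2_{1,A}}^2 .
\end{equation}
The next two lemmas are versions of estimates in \cite{T89,Fe}.

\begin{lem}\label{lem:sup}
If $|\cov_A^*\cov_As|\le M|s|+|f|$, then $\|s\|_{L^\infty}\le C(M)(\|f\|_\sharp+\|s\|_{L^2})$.
\end{lem}

\begin{proof}
Kato's inequality gives $(d^*d+1)|s|\le(M+1)|s|+|f|$ weakly. The Green kernel of $d^*d+1$ is nonnegative and at most $C\operatorname{dist}^{-2}$. Hence $\|s\|_{L^\infty}\le C(\|f\|_\sharp+\|s\|_{L^3})$. Now use $\|s\|_{L^3}\le\|s\|_{L^\infty}^{1/3}\|s\|_{L^2}^{2/3}$.
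\end{proof}

\begin{lem}\label{lem:taubes}
Suppose $\|F_A\|_{L^2}+\|F_A^+\|_{L^\infty}\le M$. If $v$ is a section of $\Lambda^+\otimes\fg_E$ and $a=d_A^*v$, then
\[
\|v\|_{L^\infty}+\|v\|_{L^2_{1,A}}+\|a\|_{L^2_{1,A}}\le C(M)\bigl(\|d_A^+a\|_\sharp+\|d_A^+a\|_{L^2}+\|v\|_{L^2}\bigr).
\]
\end{lem}

\begin{proof}
The operator $2d_A^+d_A^*-\cov_A^*\cov_A$ is an endomorphism bounded by $C(1+|F_A^+|)$. Lemma \ref{lem:sup} and integration by parts therefore give the bounds for $v$. Next,
\[
\int|a|^4=\int\langle d_A(|a|^2a),v\rangle\le C\|v\|_{L^\infty}\|a\|_{L^4}^2\|\cov_Aa\|_{L^2},
\]
so $\|a\|_{L^4}^2\le C\|v\|_{L^\infty}\|\cov_Aa\|_{L^2}$. The Bochner formula on one-forms gives
\[
\|\cov_Aa\|_{L^2}^2\le\|d_A^*a\|_{L^2}^2+2\|d_A^+a\|_{L^2}^2+C\|a\|_{L^2}^2+C\|F_A\|_{L^2}\|a\|_{L^4}^2 .
\]
Here $|d_A^*a|\le C|F_A^+||v|$, and the last term is at most linear in $\|\cov_Aa\|_{L^2}$. Rearranging proves the lemma.
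\end{proof}

Varying the metric produces an error term of size $|F_A|$, so we need a bound for $\|F_A\|_\sharp$. For anti-self-dual connections such a bound is \cite[Lemma 5.9]{FLKM}. We derive a general one from a refined Kato inequality, in the spirit of \cite{Ra,GKS}.

\begin{lem}\label{lem:sharp}
Every connection satisfies $\|F_A\|_\sharp\le C(1+\|F_A\|_{L^2}^2+\|d_A^*F_A\|_{L^2}^2)$.
\end{lem}

\begin{proof}
Let $\omega\in\Lambda^2\otimes\fg_E$ be a unit vector, and let $T\in T^*Y\otimes\Lambda^2\otimes\fg_E$ have zero alternation. The nonnegative quantity $|T|^2-|\langle T,\omega\rangle|^2+|\operatorname{tr}T|^2$ vanishes only if $T=\xi\otimes\omega$ with $\xi\wedge\omega=0$ and $\iota_\xi\omega=0$, that is, only if $T=0$. By compactness it is at least $c|T|^2$, with $0<c\le1$.

Put $F=F_A$, $J=d_A^*F$ and $u=(1+|F|^2)^{1/2}$. The Bianchi identity and the preceding paragraph give
\[
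c|\cov_AF|^2\le|\cov_AF|^2-|du|^2+|J|^2 .
\]
Pair the Bochner formula $\cov_A^*\cov_AF=d_AJ+O(|F|+|F|^2)$ with $F/u$ and integrate by parts:
\[
\int\frac{|\cov_AF|^2-|du|^2}{u}\le C\int\Bigl(\frac{|J||\cov_AF|}{u}+|F|+|F|^2\Bigr).
\]
The last two inequalities bound $\int|\cov_AF|^2/u$ by $C(1+\|F\|_{L^2}^2+\|J\|_{L^2}^2)$. Since $|d\sqrt u|^2\le|\cov_AF|^2/(4u)$, the lemma follows from \eqref{eq:basic} with $s=\sqrt u$.
\end{proof}

\subsection{Uhlenbeck compactness}
We use three standard results.
\begin{enumerate}
\item[(U1)] A connection with small energy on a ball has a Coulomb gauge in which $\|a\|_{L^2_1}\le C\|F\|_{L^2}$ \cite{U82}.
\item[(U2)] An $L^2_{1,\mathrm{loc}}$ connection with finite energy on a punctured four-ball is, near the puncture, gauge equivalent to an $L^2_1$ connection on the full ball \cite[Theorem 2.1]{U85}.
\item[(U3)] If $a\in L^2_1$ has small $L^4$ norm, $d^*a=0$, and $d^+a+(a\wedge a)^+\in L^q$ with $2\le q<4$, then $a\in L^q_{1,\mathrm{loc}}$, with the corresponding interior estimate \cite[Proposition 3.9]{FL1}.
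\end{enumerate}

\begin{lem}\label{lem:compact}
Let $\sE_n$ be systems whose coefficients converge smoothly, and let $c_n$ be configurations on a fixed bundle with $\sup|\Psi_n|$ bounded. Suppose that $\sE_n(c_n)=0$. Alternatively, suppose that $Y=\Sph$ and $\sE_n(c_n)=\sigma_n[c_n]$, where the sources $\sigma_n$ are bounded in $\sF^+$ and no energy concentrates at a point of $B_\infty$. Then:
\begin{enumerate}
\item $\|F_{A_n}^+\|_{L^\infty}$, $\|F_{A_n}\|_{L^2}$, $\|\cov_{A_n}\Psi_n\|_{L^2}$ and $\|F_{A_n}\|_\sharp$ are bounded.
\item A subsequence converges to an ideal configuration $(A,\Psi,\by)$, in gauges in which it is locally bounded in $\sC^+$ on $Y\setminus\by$.
\item Along this subsequence, $\sup|\Psi_n|\to\sup|\Psi|$.
\end{enumerate}
\end{lem}

\begin{proof}
The first equation bounds $F^+$, and the Chern--Weil formula then bounds the energy. Pairing the second equation with $\Psi$ bounds $\|\cov_A\Psi\|_{L^2}$. By the Bianchi identity,
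\[
|d_A^*F_A|=2|d_A^*F_A^+|\le C(1+|\cov_A\Psi|),
\]
so Lemma \ref{lem:sharp} completes (1).

On a ball with small energy, (U1) and (U3) give interior $L^q_1$ bounds for the connection form for $q<4$, and then the first equation gives them for all $q$. The second equation gives $L^q_2$ bounds for $\Psi$. Schauder estimates, applied to the two equations in turn, give bounds in $\sC^+$. A source does not affect this, because a transition function has one more derivative than the connection forms it relates. Patching gauges as in \cite[\S 4.4]{DK} gives a limit off a finite set.

By (U2) the limiting connection extends over that set in $L^2_1$. The limiting section is bounded and in $L^2_1$. Points have zero $L^2_1$ capacity, so the equations hold weakly across them, and the same bootstrap applies. Since $F^+$ is bounded, the energy lost at a point equals $8\pi^2$ times the charge lost. That charge is an integer, because the Chern--Simons invariants converge on small spheres. This proves (2).

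Finally, the second equation gives $d^*d|\Psi_n|^2\le C$. On a small ball of radius $\varrho$, the maximum of $|\Psi_n|^2$ therefore exceeds its boundary maximum by at most $C\varrho^2$. This proves (3).
\end{proof}

\section{An isotopy theorem for ideal solutions}\label{sec:isotopy}

\subsection{Horizontal lifts}
Let $\sE_p$ be a smooth family of systems on $\Sph$, with $p$ in a finite-dimensional manifold $\sP$. Let $f$ be a smooth map from an open subset of $\sP\times\sC(B_\infty)$ to the sources of class $\sF^+$. Consider
\begin{equation}\label{eq:sphere}
\sE_p(c)-f(p,\hat c)[c]=0 .
\end{equation}
Let $\bar\sM$ be the space of ideal solutions $q=(p,c,\by)$ which have total charge $\kappa_i$ on the $i$-th sphere, have no ideal point in $B_\infty$, and satisfy $\sup|\Psi|<1$.

This space is locally compact. Indeed, each point has a neighborhood, defined by closed conditions, in which $p$ stays in a compact set, $f$ is bounded, $\sup|\Psi|$ stays away from $1$, and the energy of a fixed open set containing $B_\infty$ is small. Lemma \ref{lem:compact} shows that this neighborhood is compact. It also shows that, within one stratum, Uhlenbeck convergence is ordinary convergence.

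Let $L_q$ be the derivative of \eqref{eq:sphere} with respect to $c$, and define
\[
T_q:C^{k+1,\alpha}\oplus C^{k,\alpha}\to\sF,\qquad T_q(v,\phi)=L_q(d_A^*v,\phi),
\]
where $v$ is a self-dual form. This is a compact perturbation of $d_A^+d_A^*\oplus\cov_A^*\cov_A$, so it has index zero. Let $\bar\sM^*$ be the set on which it is invertible. The strata of $\bar\sM^*$ are manifolds. At level $j$, with the ideal points held fixed, the dimension is $\dim\sP+8(\ell-j)$.

For $q\in\bar\sM^*$ and $\dot p\in T_p\sP$, let $-\eta$ be the derivative of \eqref{eq:sphere} in the direction $\dot p$, and solve $T_q(v,\phi)=\eta$. The \emph{horizontal lift} of $\dot p$ is the vector
\[
(\dot p,\dot c,\dot\by)=(\dot p,(a,\phi),0),\qquad a=d_A^*v .
\]
It is tangent to the stratum of $q$ and varies smoothly along that stratum.

\begin{prop}\label{prop:lift}
The set $\bar\sM^*$ is open. Suppose that $q_n\to q\in\bar\sM^*$ and $\dot p_n\to\dot p$, and let $S$ be the finite set where $|F_{A_n}|^2$ concentrates. Then the horizontal lifts $(a_n,\phi_n)$ are bounded in $L^2_{1,A_n}(\Sph)$. On compact subsets of $\Sph\setminus S$ they are bounded in $C^{k+1,\alpha}$, in the gauges of Lemma \ref{lem:compact}, and converge in $C^{k,\alpha}$ to the horizontal lift at $q$.
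\end{prop}

\begin{proof}
We may pass to subsequences, and so assume that the $q_n$ have the same level. Put
\[
|(v,\phi)|_*=\|v\|_{L^2}+\|\phi\|_{L^2}+\|(a,\phi)\|_{C^{k,\alpha}(B_\infty)} .
\]
Consider first solutions of $T_{q_n}(v_n,\phi_n)=\theta_n\eta_n$ with $0\le\theta_n\le1$ and $|(v_n,\phi_n)|_*\le1$. We drop the index $n$ in the estimates.

The derivatives of the term $f(p,\hat c)[c]$ in the directions $(a,\phi)$ and $\dot p$ are bounded in $\sF^+$, because $(p_n,\hat c_n)$ converges. The first component of the equation therefore gives
\[
|d_A^+a|\le C(1+|\phi|+|F_A|).
\]
By Lemmas \ref{lem:taubes} and \ref{lem:compact}(1),
\begin{equation}\label{eq:est1}
\|v\|_{L^\infty}+\|v\|_{L^2_{1,A}}+\|a\|_{L^2_{1,A}}\le C(1+\|\phi\|_{L^3}).
\end{equation}
The second component has the form $\cov_A^*\cov_A\phi=\cov_A^*G_1+G_0$, where
\[
|G_1|\le C(1+|a|+|\cov_A\Psi|),\qquad
|G_0|\le C\bigl(|\phi|+|\cov_A\phi|+(1+|a|)(1+|\cov_A\Psi|)\bigr).
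\]
Pair it with $\phi$, and use $\|\phi\|_{L^2}\le1$ and the bound for $\|\cov_A\Psi\|_{L^2}$. This gives
\begin{equation}\label{eq:est2}
\|\phi\|_{L^2_{1,A}}\le C(1+\|a\|_{L^4}).
\end{equation}
Since $\|\phi\|_{L^3}\le\|\phi\|_{L^4}^{2/3}$, inequalities \eqref{eq:basic}, \eqref{eq:est1} and \eqref{eq:est2} bound both left-hand sides.

Away from $S$ the configurations are locally bounded in $\sC^+$. Interior estimates, applied to the two components in turn, bound $v_n$ in $C^{k+2,\alpha}$ and $\phi_n$ in $C^{k+1,\alpha}$ there. Pass to a subsequence with $\theta_n\to\theta$ and with a local limit $(v,\phi)$. The sections $v$, $a$, $\phi$ are in $L^2_1$, so $T_q(v,\phi)=\theta\eta$ holds weakly across $S$, and hence classically. The $L^4$ bounds prevent loss of $L^2$ norm at $S$. Thus $|(v_n,\phi_n)|_*\to|(v,\phi)|_*$.

Suppose that $T_{q_n}$ had a kernel for infinitely many $n$, or that the lifts were unbounded in $|\cdot|_*$. After normalizing we would have $|(v_n,\phi_n)|_*=1$ and $\theta_n\to0$, and the limit would be a nonzero element of $\Ker T_q$. So neither occurs. The preceding argument now applies to a fixed multiple of the lifts. Their limit is unique because $T_q$ is injective.
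\end{proof}

Call a function $h$ on $\bar\sM^*$ \emph{tame} if it is continuous and smooth on strata, and if its derivative along horizontal lifts, $Hh(q)\in T_p^*\sP$, is continuous in $q$.

\begin{lem}\label{lem:tame}
The following functions are tame:
\begin{enumerate}
\item smooth functions of $(p,\hat c)$;
\item integrals, over a fixed domain, of smooth gauge-invariant densities $I_p(\Psi)$;
\item integrals $\int\varphi_p\,d\nu_c$, where $\varphi_p$ is a smooth family of functions on $\Sph$.
\end{enumerate}
\end{lem}

\begin{proof}
Case (1) is immediate from Proposition \ref{prop:lift}. In case (2) the derivative is $\int(\partial_{\dot p}I_p+I_p'(\Psi)\phi)$. In case (3) it is $\int\partial_{\dot p}\varphi_p\,d\nu_c$ plus a constant multiple of $\int d\varphi_p\wedge\operatorname{tr}(a\wedge F_A)$. Along a convergent sequence, the integrands containing $\phi$ or $a$ converge off a finite set and are bounded in $L^{4/3}$. Their integrals therefore converge.
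\end{proof}

\subsection{Continuity of the flow}

\begin{thm}\label{thm:flow}
Let $\sO\subset\bar\sM^*$ be open, and let $q\mapsto\dot p(q)\in T_p\sP$ be continuous on $\sO$ and smooth on strata. The flows of its horizontal lift on the strata together form a continuous local flow, whose domain is open in $\RR\times\sO$.
\end{thm}

\begin{proof}
Let $J\subset\sO$ be compact. Represent an integral curve in $J$ on a fixed bundle, with $\dot c=(a,\phi)$. Proposition \ref{prop:lift} bounds $\|d_Aa\|_{L^2}$ on $J$, so
\begin{equation}\label{eq:lip}
\|F_{A(t)}-F_{A(t')}\|_{L^2}\le C|t-t'| .
\end{equation}
Here and in the next step, norms are taken in one metric; over a time interval of length $t_0$ the metric changes by a factor $1+O(t_0)$.

\emph{Step 1. There is $t_0>0$ with the following property. If $\gamma_n:[0,t_n]\to J$ are integral curves with $t_n\le t_0$, and both $\gamma_n(0)$ and $\gamma_n(t_n)$ converge, then the limits have the same ideal points and multiplicities.}

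The ideal points are constant along each $\gamma_n$. By \eqref{eq:lip}, the square roots of the energies of any ball at the two ends of $\gamma_n$ differ by at most $Ct_0$. Pass to the limit and shrink the ball to a point. The two multiplicities $j,j'\le\ell$ there satisfy $|\sqrt j-\sqrt{j'}|\le Ct_0$, so they are equal if $t_0$ is small.

In particular, a curve which stays in $J$ for a bounded time has its limit points in its own stratum. It can therefore be continued.

\emph{Step 2. If, in Step 1, $\gamma_n(0)\to q=(p,c,\by)$, then the $\gamma_n$ converge uniformly to the integral curve through $q$.}

Assume that $t_n$ converges, and extend $\gamma_n$ as a constant beyond $t_n$. By Step 1 and Proposition \ref{prop:lift}, the covariant derivatives of $\dot c_n(t)$ of order at most $k+1$ are bounded on compact subsets of $\Sph\setminus\by$, uniformly in $t$ and large $n$. Choose time-independent gauges in which $c_n(0)$ converges and is locally bounded in $\sC^+$. We have
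\[
c_n(t)=c_n(0)+\int_0^t\dot c_n .
\]
A covariant derivative of order $i$ differs from the ordinary one by terms containing fewer than $i$ derivatives of the section and of the connection. Induction on $i$ therefore bounds $c_n(t)$ and $\dot c_n(t)$ locally in $C^{k+1}$. So a subsequence of $(p_n(t),c_n(t))$ converges, uniformly in $t$ and locally in $C^{k,\alpha}$, to some $(p(t),c(t))$ on $\Sph\setminus\by$.

If $t_n'\to t$, every limit point of $\gamma_n(t_n')$ has ideal points $\by$ and restricts to $(p(t),c(t))$. This determines it; call it $\gamma(t)$. Thus $\gamma_n\to\gamma$ uniformly, and $\gamma$ is a continuous path in one stratum. By Proposition \ref{prop:lift} and dominated convergence, $(p(t),c(t))$ satisfies the integrated flow equation on $\Sph\setminus\by$.

Along $\gamma$ no energy concentrates, so the bounds of Proposition \ref{prop:lift} hold on all of $\Sph$. The same induction shows that $c(t)-c(0)$ is Lipschitz in $t$ for the uniform $C^{k+1}$ norm on $\Sph\setminus\by$. Hence $c(t)$ extends over $\by$ to a continuous path in $\sC$ which solves the flow equation. Uniqueness of integral curves on the stratum completes Step 2.

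\emph{Step 3.} Let $\gamma$ be an integral curve on $[0,T]$, and choose $J$ to be a compact neighborhood of its image. Let $q_n\to\gamma(0)$. Follow the curve through $q_n$ until time $T$ or until it leaves the interior of $J$, whichever comes first. This is possible by Step 1. Finitely many applications of Step 2 show that these curves converge uniformly to $\gamma$. For large $n$ they therefore stay in the interior of $J$ until time $T$. Negative times are treated in the same way.
\end{proof}

Horizontal lifts are defined without choices. Consequently the flow commutes with every symmetry of equation \eqref{eq:sphere} which preserves $\dot p(\cdot)$.

\section{Gluing regular solutions}\label{sec:gluing}

Let $\sE_z$ be a smooth family of systems on $(X,g)$, with $z$ in a Euclidean space $Z$. Let $\varphi(c)=\int_XI(\Psi)$, where $I$ is a smooth gauge-invariant function with values in $\RR^d$. We consider the equations
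\begin{equation}\label{eq:constrained}
\sE_z(c)=0,\qquad\varphi(c)=0
\end{equation}
for the unknowns $(z,c)$.

\begin{thm}\label{thm:regular}
Let $U$ be an open subset of the moduli space of \eqref{eq:constrained} on $E_\ell$. Suppose that its closure is compact and consists of regular solutions with $\sup|\Psi|<M_0$. Let $\bar\sX$ be the space of ideal solutions on $E$ with $\sup|\Psi|<M_0$.

For every stratum $\Sigma\subset\Sym^\ell(X)$ there is a homeomorphism $\bga$ between open neighborhoods of $U\times\Sigma$ in $\Gl(U,\Sigma)$ and in $\bar\sX$. Its image consists of regular solutions, it is a level-preserving diffeomorphism on strata, and at level $\ell$
\begin{equation}\label{eq:lowest}
\bga\bigl(b,\bx,([\Theta,\by_i])_i\bigr)=\Bigl(b,\sum_i\exp_{x_i}\by_i\Bigr).
\end{equation}
Suppose a compact group acts orthogonally on $Z$ and $\RR^d$ and by parallel isometries on $S_1$ and $S_2$, preserving the equations and $U$. Then $\bga$ can be chosen equivariant.
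\end{thm}

The proof occupies this section. All the constructions commute with a symmetry group as in the statement, and we always choose neighborhoods and auxiliary metrics to be invariant.

\subsection{Cutting and filling on the four-sphere}
Fix a nonzero radial function $\upsilon\ge0$ on $S^4$ which vanishes on $B_{10}$. The \emph{model system} uses $g_0$ and product auxiliary connections:
\[
\sE^0(c)=(F_A^+,\ \cov_A^*\cov_A\Psi+\upsilon\Psi).
\]
Integration by parts shows that its solutions are the instantons, with $\Psi=0$. In this subsection $\sE$ is a system whose coefficients are sufficiently close to those of $\sE^0$, in $C^\infty$ on $\{|\Psi|\le1\}$.

\begin{lem}\label{lem:small}
For every small source $\sigma$, the equation $\sE(w)=\sigma[w]$ has exactly one solution $\sfR(\sigma)$, up to gauge, in a fixed neighborhood of $(\Theta,0)$. It depends smoothly on $\sigma$ and on parameters in $\sE$. The linearization $L_0$ of this equation at $\sfR(\sigma)$, with $\sigma$ fixed, is bijective modulo gauge, and $(v,\phi)\mapsto L_0(d_A^*v,\phi)$ is invertible.
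\end{lem}

\begin{proof}
The condition $d^*a=0$ defines a slice for the framed gauge group at $\Theta$. Since $b^1(S^4)=b^+(S^4)=0$, the operators $d^+|_{\Ker d^*}$ and $d^+d^*$ are invertible, and so is $\cov^*\cov+\upsilon$. Apply the implicit function theorem at $\sE=\sE^0$, $\sigma=0$.
\end{proof}

Fix smooth radial cutoff functions as follows.
\begin{itemize}
\item $\beta=1$ on $B_6$ and $\beta=0$ outside $B_7$.
\item $\zeta_1=0$ on $B_2$ and $\zeta_1=1$ outside $B_3$.
\item $\zeta_2=1$ on $\{2\le|y|\le3\}$, with support in $\{3/2\le|y|\le7/2\}$.
\item $\zeta_3=0$ on $B_4$ and $\zeta_3=1$ outside $B_5$.
\end{itemize}

Let $c$ be an ideal configuration on $B_8$ which is small on $\Omega$. A \emph{framing} of $c$ is a choice of Coulomb trivialization on $\Omega$. Given one, define $\Cut c$ on $S^4$ to be $c$ on $B_6$, to be $\beta c$ in that trivialization on $\Omega$, and to be $(\Theta,0)$ outside $B_7$. Framings of $c$ correspond to frames of $\Cut c$ at $\infty$. When $c$ is small on all of $B_8$, define a source $\sff(c)$ by
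\begin{equation}\label{eq:f}
\sff(c)[\Cut c]=\sE(\beta c)-\beta\sE(c)\quad\text{on }\Omega,
\end{equation}
and by zero elsewhere. It is supported in $\{6\le|y|\le7\}$. The highest derivatives cancel in \eqref{eq:f}, so $\sff$ is a smooth map into $\sF^+$.

Now let $c$ be an ideal configuration on $S^4$ with $\hat c$ small. Put $r(c)=\sfR(\zeta_3\sE(\hat c))$ and
\[
\Fill c=\begin{cases}r(c)&\text{on }B_2,\\ \zeta_1\hat c+(1-\zeta_1)\widehat{r(c)}&\text{on }B_\infty .\end{cases}
\]
This is a small configuration on the trivial bundle, and it equals $c$ outside $B_3$. Define a source $\sfs(c)$ by
\[
\sfs(c)[\Fill c]=\zeta_2\,\sE(\Fill c).
\]
All three of $r(c)$, $\Fill c$ and $\sfs(c)$ are smooth functions of $\hat c$. If $\sigma$ vanishes on $B_5$, the definitions give
\begin{equation}\label{eq:retract}
r(\sfR(\sigma))=\Fill\sfR(\sigma)=\sfR(\sigma),\qquad\sfs(\sfR(\sigma))=0 .
\end{equation}

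\subsection{Transplanting the equations}
Let $N$ be a precompact neighborhood of $\bar U$ in the moduli space of regular solutions of $\sE_z(c)=0$ on $E_\ell$, without the constraint. Then $\varphi$ is a submersion on $N$ along $U$. Let $\tilde N$ be the manifold of gauge-equivalence classes of the following data:
\begin{itemize}
\item a solution $(z,b)$ in $N$;
\item an ordered tuple $(x_1,\dots,x_m)$ representing a point $\bx\in\Sigma$;
\item frames of $TX$, $S_1$, $S_2$ and $E_\ell$ at each $x_i$.
\end{itemize}
Changes of frame and permutations preserving multiplicities form a compact group $G$, and $\tilde N/G=N\times\Sigma$. Let $\tilde U$ be the preimage of $U\times\Sigma$.

Choose a small constant $\delta>0$ and a small smooth function $\eps>0$ on $\Sigma$. Use the frames to define disjoint charts
\[
\iota_i(y)=\exp_{x_i}(\eps y),\qquad y\in B_{10}.
\]
On them, trivialize $S_1$, $S_2$ and $\det E$ by radial parallel transport, and absorb half the connection form of $\det E$ into that of $S_2$. Multiply the metric by $\eps^{-2}$ and $\Psi$ by $\delta$. This replaces $B$, $P$ and $Q$ by $\eps B$, $\eps^2P(\cdot/\delta)$ and $\eps^2\delta Q(\cdot/\delta)$.

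For fixed $\delta$, the rescaled coefficients converge to those of $\sE^0$ as $\eps\to0$, uniformly for $z$ in a bounded open set $Z_0$ containing the values of $z$ on $\bar N$. In radial gauge the rescaled backgrounds are $O(\delta+\eps)$. We fix first $\delta<1/M_0$ and then $\eps$ so that the backgrounds and coefficients lie well inside the neighborhoods of the preceding subsection.

Let $\zeta_4$ be radial, equal to $1$ on $B_8$ and supported in $B_9$. For $t\in(-1,2)$, define a system $\sE_{z,t}$ on $\Sph$. Its coefficients on the $i$-th sphere are $1-t\zeta_4$ times those of $\sE^0$ plus $t\zeta_4$ times the rescaled coefficients at $x_i$. Thus $\sE_{z,0}=\sE^0$, while $\sE_{z,1}$ agrees with $\sE_z$ on the balls $B_8$. We suppress its dependence on the points and frames.

If a configuration $c_0$ on $E_\ell$ is small on $\iota_i(B_8)$, a frame of $E_\ell$ at $x_i$ is equivalent to a framing. Indeed, the Coulomb trivialization of $\Cut c_0$ over $S^4$ identifies the fibers at $0$ and $\infty$. For a source $s$ on $\Sph$ supported in $\{3/2\le|y|\le7/2\}$, we can therefore consider the equation
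\begin{equation}\label{eq:outer}
\sE_z(c_0)=s[\Cut c_0]\quad\text{on }X .
\end{equation}

\begin{lem}\label{lem:outer}
For $n\in\tilde N$ and small $s$ there is a solution $(z,c_0)=C(n,s)$ of \eqref{eq:outer}, with the points and frames of $n$, such that $C(n,0)=n$. The map $C$ is $G$-equivariant. Near each point of $\tilde N$, every solution with small $s$ is gauge equivalent to $C(n,s)$ for a unique nearby $n$. The quantities $z$, $\varphi(c_0)$ and $\iota_i^*c_0$ depend smoothly on $(n,s)$.
\end{lem}

\begin{proof}
Let $L_n$ be the linearization of $\sE_z(c)$ in $(z,c)$ at $n$, and let $L_n^*$ be its formal adjoint. The operator
\[
L_nL_n^*:C^{k+1,\alpha}\oplus C^{k+2,\alpha}\to\sF
\]
is a compact perturbation of $d_A^+d_A^*\oplus(\cov_A^*\cov_A)^2$. It is injective because $L_n$ is onto, and so it is invertible. The implicit function theorem gives a unique small $\eta$ for which $C(n,s)=n+L_n^*\eta$ solves \eqref{eq:outer}.

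Since $\Ran L_n^*$ is a closed complement to $\Ker L_n$, the map $(n,\eta)\mapsto n+L_n^*\eta$ is a local diffeomorphism onto the space of framed pairs $(z,c_0)$ modulo gauge. This proves the assertion about all nearby solutions.

To let the points and frames vary, pull everything back by a local smooth family of diffeomorphisms of $X$, covered by bundle isometries, which makes the charts and their trivializations constant. Only the coefficients then vary, and they vary smoothly. The quantities listed in the lemma do not depend on this family, which proves their smoothness.
\end{proof}

\subsection{The interpolating equations}
Let $p=(n,z,t)\in\tilde N\times Z_0\times(-1,2)$, and compute $\sfR$, $r$, $\Fill$, $\sfs$ and $\sff$ using $\sE_{z,t}$. For an ideal configuration $c$ on $\Sph$, put $(z_0,c_0)=C(n,t\,\sfs(c))$ and consider
\begin{equation}\label{eq:interp}
\sE_{z,t}(c)=t\,\sff(c_0)[\Fill c].
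\end{equation}
The right-hand side is supported where $c=\Fill c$. The Coulomb trivializations of $c$ and $\Fill c$ differ there by a $C^{k+1,\alpha}$ gauge transformation which depends smoothly on $(p,\hat c)$. So \eqref{eq:interp} has the form \eqref{eq:sphere}, with $f$ supported in $\{6\le|y|\le7\}$.

We also impose $h=(h_1,h_2,h_3)=0$, where
\begin{align*}
h_1&=z-z_0,\\
h_2&=\varphi(c_0)+t\sum_i\int_{\iota_i(B_4)}\bigl(I(c)-I(\Fill c)\bigr),\\
h_3&=\Bigl(\int_{\RR^4}y\,(d\nu_c-d\nu_{r(c)})\Bigr)_{i=1,\dots,m}.
\end{align*}
In $h_2$ the configurations are rescaled back to $X$, and in $h_3$ there is one integral for each sphere. The function $h$ is tame by Lemma \ref{lem:tame}. For $h_3$, note that $y$ is integrable on $(S^4,g_0)$, so that
\begin{equation}\label{eq:center}
h_3=\int(1-\zeta_1)y\,d\nu_c+\text{a smooth function of $\hat c$ and the coefficients}.
\end{equation}

\begin{lem}\label{lem:central}
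Let $b$ be the configuration underlying $n$. Then $c^p=\sfR(t\,\sff(b))$ solves \eqref{eq:interp}, and $T$ is invertible at $c^p$. At an ideal solution $(p,c^p,\by)$,
\begin{equation}\label{eq:hcentral}
h=\Bigl(z-z(n),\ \varphi(b),\ \bigl(\textstyle\sum_{y\in\by_i}y\bigr)_i\Bigr).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:retract}, for every small $\sigma$ supported in $\{6\le|y|\le7\}$ we have
\begin{equation}\label{eq:constant}
f\bigl(p,\widehat{\sfR(\sigma)}\bigr)=t\,\sff(b).
\end{equation}
Hence $c^p$ is a solution, and \eqref{eq:hcentral} also follows from \eqref{eq:retract}.

Suppose $T(v,\phi)=0$ and put $\dot c=(d_A^*v,\phi)$. Then $L_0\dot c=\dot\sigma[c^p]$, where $\dot\sigma$ is the derivative of $f$ along $\dot c$. By Lemma \ref{lem:small}, $\dot c=D\sfR(\dot\sigma)$ modulo gauge. Differentiating \eqref{eq:constant} now shows that $\dot\sigma=0$. So $L_0\dot c=0$, and Lemma \ref{lem:small} gives $(v,\phi)=0$.
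\end{proof}

We call $(p,c^p,\sum\kappa_i\cdot0)$ a \emph{central point} if $n\in\tilde U$ and $z=z(n)$. Let $\sQ_t$ be the space of ideal solutions of \eqref{eq:interp} with the given $t$ and with $h=0$. Its central points form a copy of $\tilde U$. By Lemma \ref{lem:central}, the solutions of level $\ell$ near $(p,c^p,\by)$ again have that form. So $Hh$ can be computed there by differentiating \eqref{eq:hcentral}. In particular, near the central points $(h_1,h_2)$ is a submersion on every stratum, even when only $z$ and the point of $N$ are varied horizontally.

\subsection{The two ends of the interpolation}
At $t=0$, equation \eqref{eq:interp} is $\sE^0(c)=0$, and $r(c)=(\Theta,0)$ for its solutions. The constraints say that $z=z(n)$, that $\varphi(b)=0$, and that the instantons are mass-centered. Identify the $i$-th sphere with $T_{x_i}X\cup\{\infty\}$ by $y\mapsto\eps y$. Then, near $U\times\Sigma$,
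\begin{equation}\label{eq:end0}
\sQ_0/G=\Gl(U,\Sigma).
\end{equation}

\begin{prop}\label{prop:end1}
There is a homeomorphism between neighborhoods of $U\times\Sigma$ in $\sQ_1/G$ and in $\bar\sX$. It sends $(p,c^p,\by)$ to $(b,\sum\iota_i(\by_i))$. Its image consists of regular solutions, and it is a diffeomorphism on strata.
\end{prop}

\begin{proof}
\emph{Step 1: an exact correspondence.} Fix the points and the auxiliary frames, and work near a central point. For now we impose only $h_1=0$.

Let $(z,c_X)$ be an ideal solution of $\sE_z(c_X)=0$ near $(b,\bx)$, with a framing on each annulus $\iota_i(\Omega)$. Put $c=\Cut c_X$ and $w=\Fill c$. Define $c_0$ to be $w$ on the balls $B_6$ and $c_X$ outside the balls $B_3$. These agree on the overlap, $c_0$ is close to $b$, and $\Cut c_0=w$.

On $B_6$ the section $\sE_{z,1}(w)$ is supported in $\{2\le|y|\le3\}$, so $c_0$ solves \eqref{eq:outer} with $s=\sfs(c)$. Thus $(z,c_0)=C(n,\sfs(c))$ for a unique $n$. Since $c_0=c_X$ on $\Omega$, formula \eqref{eq:f} gives $\sE_{z,1}(c)=\sff(c_0)[w]$. Hence $(n,z,c)$ solves \eqref{eq:interp} with $t=1$ and $h_1=0$.

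Conversely, suppose that $(n,z,c)$ is such a solution. Put $w=\Fill c$ and $w'=\Cut c_0$. We claim that both solve the equation of Lemma \ref{lem:small} with the source
\[
\sigma=\sfs(c)+\sff(c_0).
\]
On $B_2$ we have $\sE_{z,1}(w)=\sE_{z,1}(r(c))=0$. Outside $B_3$ we have $\sE_{z,1}(w)=\sff(c_0)[w]$, by \eqref{eq:interp}. The part in between is $\sfs(c)[w]$ by definition. For $w'$, the claim is \eqref{eq:outer} on $B_6$, and follows from \eqref{eq:f} on $\Omega$, where $\sE_z(c_0)=0$.

By uniqueness in Lemma \ref{lem:small}, there is a frame-preserving isomorphism $w\cong w'$, necessarily unique. On $\{3\le|y|\le6\}$ it identifies $c$ with $c_0$. Use it to join $c$ on the balls $B_6$ to $c_0$ outside the balls $B_3$. The result is a framed solution $c_X$. We have $\Cut c_X=c$, since outside $B_3$ both equal $w'=w$.

The two constructions are therefore inverse to each other. They also show that $h_2=\varphi(c_X)$. Both are continuous in the Uhlenbeck topology, since they leave the balls $B_1$ unchanged and are given elsewhere by continuous operations in $\sC$. This remains true when the points and frames vary. To see this, use the diffeomorphisms in the proof of Lemma \ref{lem:outer} and the fact that solutions on $X$ converge in $C^\infty$ away from the ideal points.

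\emph{Step 2: regularity and smoothness.} Fix again the points and auxiliary frames, and fix the ideal points, of total multiplicity $j$. The map $(z,c_X)\mapsto(n,z,c)$ is defined and smooth even when $c_X$ is not a solution, if $n$ is determined by $(z,c_0)=n+L_n^*\eta$. The computation in Step 1 shows that the errors in \eqref{eq:outer}, in the identity $(z,c_0)=C(n,\sfs(c))$, and in \eqref{eq:interp} are all $O(\|\sE_z(c_X)\|_\sF)$. So the derivative of this map sends solutions of the linearized equation on $X$ to tangent vectors of the manifold defined by \eqref{eq:interp} and $h_1=0$.

This linear map is injective modulo gauge. Indeed, $(n,z,c)$ determines $c_0$ to first order, and $c_X$ is recovered smoothly from $c$ and $c_0$ by matching the Coulomb trivializations of $\Fill c$ and $\Cut c_0$.

Let $d_0$ be the dimension of the framed background space. The target has dimension $d_0+8(\ell-j)$. This is also the index of the framed problem on $X$. The kernel of that problem thus has dimension at most its index, so its cokernel vanishes and our linear map is an isomorphism. Since $(h_1,h_2)$ is a submersion, $(z,c_X)$ is regular for \eqref{eq:constrained} whenever $\varphi(c_X)=0$.

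The solutions $c_X$ now form $C^\infty$ families, so the map remains smooth when the points, frames and ideal points vary. It preserves these variables. Hence it is a diffeomorphism on strata.

\emph{Step 3: the centers.} By Lemma \ref{lem:germ} and division by $G$, we have identified $\sQ_1/G$, near $U\times\Sigma$, with the set of pairs $(\bx,c_X)\in\Sigma\times\bar\sX$ for which $h_3=0$. It remains to show that $\bx$ is determined by $c_X$.

Choose local frame fields. By \eqref{eq:center} and $C^\infty$ convergence away from the ideal points, $h_3$ is differentiable in $\bx$, and both it and its derivative are continuous in $(\bx,c_X)$. If $c_X=(b,\bx')$ with $\bx'\in\Sigma$ near $\bx$, then \eqref{eq:hcentral} gives $h_3=(\kappa_i\iota_i^{-1}(x_i'))_i$. The derivative of this expression in $\bx$ at $\bx=\bx'$ is invertible.

The implicit function theorem with parameters shows that $h_3=0$ has a locally unique solution $\bx(c_X)$, which is continuous and is smooth on strata. Forgetting $\bx$ is therefore a local homeomorphism along $U\times\Sigma$ and a local diffeomorphism on strata. A second application of Lemma \ref{lem:germ} completes the proof.
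\end{proof}

\subsection{Construction of the gluing map}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
We shall flow from $\sQ_0$ to $\sQ_1$. Horizontal lifts do not move ideal points, so we add translation parameters in order to preserve $h_3$.

Choose a radial diffeomorphism from the interior of $B_{1/2}$ onto $\RR^4$ which is the identity near $0$ and has radial part $\exp((\frac12-|y|)^{-1})$ near the boundary. Conjugate the translations of $\RR^4$ by it. Their generators vanish to infinite order at the boundary. We obtain a smooth $\SO(4)$-equivariant action $u\mapsto\theta_u$ of $\RR^4$ on $S^4$, supported in $B_{1/2}$, with $\theta_u(y)=y+u$ for small $y$ and $u$.

Let
\[
\sP=\tilde N\times Z_0\times(-1,2)\times\RR^{4m}.
\]
Define the equation and the function $h$ at the parameter $u\in\RR^{4m}$ by transporting those at $u=0$ by $\theta_u$. Since $\theta_u$ is the identity on $B_\infty$, the equation still has the form \eqref{eq:sphere}, and $h$ is still tame. The group $\RR^{4m}$ acts freely by symmetries, with slice $\{u=0\}$. Its action on strata is smooth, by interior regularity on $B_1$, where there is no source.

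In \eqref{eq:hcentral} the last entry becomes $(\sum_{y\in\by_i}\theta_{-u_i}(y))_i$. At a central point its derivative in $u_i$ is $-\kappa_i$ times the identity. Therefore $Hh$, restricted to $\Ker dt$, is surjective at the central points. By tameness it is surjective on an invariant open neighborhood $\sO$ of them. Choose an invariant metric on $\sP$. On $\sO$ put
\[
\dot p(q)=\partial_t+e(q),
\]
where $e(q)$ is the shortest vector in $\Ker dt$ such that $Hh(\partial_t+e(q))=0$. This is continuous and smooth on strata. Its flow preserves $h$ and increases $t$ at unit speed.

The expression \eqref{eq:hcentral} does not depend on $t$, so $e=0$ at every point $(p,c^p,\by)$. In particular, the integral curve through a central point consists of central points and exists for $0\le t\le1$. By Theorem \ref{thm:flow}, the time-one map is defined on an open neighborhood of the central points at $t=0$. It is a homeomorphism onto an open neighborhood of those at $t=1$, with the backward flow as its inverse, and it is a diffeomorphism on strata.

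Restrict to $h=0$ and divide by $\RR^{4m}$ and by $G$. This gives a homeomorphism between neighborhoods of $U\times\Sigma$ in $\sQ_0/G$ and $\sQ_1/G$. Composing with \eqref{eq:end0} and Proposition \ref{prop:end1} defines $\bga$. Formula \eqref{eq:lowest} holds because $e=0$ at level $\ell$.
\end{proof}

\section{Eigenvalue estimates}\label{sec:eigen}

\subsection{Continuity of the spectrum}

\begin{lem}\label{lem:spectrum}
Suppose that $A_n\to A$ locally off a finite set $\bx$, where $A$ is a connection over all of $X$. On each of the two summands, the $i$-th eigenvalue of $\Delta_{A_n}$ converges to that of $\Delta_A$. Unit eigensections with bounded eigenvalues are uniformly bounded. A subsequence of them converges, locally off $\bx$ and in $L^2$, to a unit eigensection of $\Delta_A$.
\end{lem}

\begin{proof}
Sections supported away from $\bx$ are dense in $L^2_{1,A}$. The min-max principle therefore bounds the upper limit of the $i$-th eigenvalue by the $i$-th eigenvalue of $\Delta_A$.

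Unit eigensections with bounded eigenvalues are bounded in $L^2_{1,A_n}$, and in $L^\infty$ by Lemma \ref{lem:sup}. Interior estimates give a locally convergent subsequence, and the $L^\infty$ bound gives convergence in $L^2$. The limit is in $L^2_{1,A}$, so it satisfies the eigenvalue equation across $\bx$. Orthonormality passes to the limit, which gives the opposite inequality for the eigenvalues.
\end{proof}

Thus the condition that $\mu$ is not an eigenvalue is open in the Uhlenbeck topology. Where it holds, the ranks of $\Pi_A$ on the two summands are locally constant.

\subsection{A uniform spectral gap}
Put $\fT=(1\oplus\sD_A^*)\fS$. At a monopole $b$, the operator $D\fT=(1\oplus\sD_A^*)D\fS$ has closed range of finite codimension. The orthogonal complement of this range is
\[
\sN_b=\{(v,\eta):(D\fS)^*(v,\sD_A\eta)=0\},
\]
and it contains $0\oplus\Ker\sD_A$.

\begin{prop}\label{prop:gap}
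There are $\Upsilon$ and $\mu$ such that, for every $b=(A,\Phi)$ in $K$, the number $\mu$ is not an eigenvalue of $\Delta_A$ and $\Pi_A$ is injective on $\sN_b$. Moreover, the real rank $r'$ of $\Pi_A$ on $\Lambda^+\otimes\fg_E$ and its complex rank $r''$ on $V^+$ do not depend on $b$.
\end{prop}

\begin{proof}
The operators $D\fS(D\fS)^*$ and $\sD_A$ are elliptic, and $K$ is compact. So the pairs $(b,\omega)$ with $b\in K$, $\omega\in\sN_b$ and $\sup|\omega|=1$ form a compact set modulo gauge, and $|\cov_A\omega|\le C$ on it. Choose a net $y_1,\dots,y_q$ in $X$ so fine that each such $\omega$ satisfies $|\omega(y_i)|\ge\frac12$ for some $i$.

Consider $\cov_A^*\cov_A$ with Dirichlet conditions on the disjoint balls $B(y_i,\varrho)$. In radial gauge and after rescaling, it converges as $\varrho\to0$ to the Euclidean Laplacian on the unit ball, uniformly over $K$. Let $\lambda_1<\lambda_2$ be the first two scalar Dirichlet eigenvalues of the unit ball, and let $f_1>0$ be the first eigenfunction. Put
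\[
\mu=(\lambda_1+\lambda_2)/(2\varrho^2).
\]
For small $\varrho$, this is not a Dirichlet eigenvalue for any $b\in K$, and the eigenspaces below $\mu$ have ranks $9q$ and $4q$. After rescaling, they contain a section close to $f_1\,\omega(y_i)$ on the $i$-th ball, while $\omega$ is close to the constant $\omega(y_i)$ there. So no $\omega$ as above is orthogonal to them. Fix such a $\varrho$.

Let $\Upsilon_0\ge0$ be smooth and vanish exactly on the closed balls, and take $\Upsilon=T\Upsilon_0$. Let $T\to\infty$ along a sequence, and let $b_T\to b$ in $K$. By min-max, the eigenvalues of $\Delta_{A_T}$ are at most the corresponding Dirichlet eigenvalues. Unit eigensections $\xi_T$ with bounded eigenvalues are bounded in $L^2_1$ and satisfy $\int\Upsilon_0|\xi_T|^2\le C/T$. Their $L^2$ limits are in $L^2_1$ and vanish outside the balls, so they are Dirichlet eigensections for $b$.

Hence the eigenvalues, and the projections below $\mu$, converge to the Dirichlet ones. If one of the assertions failed for arbitrarily large $T$, compactness would give a contradiction with the choice of $\varrho$.
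\end{proof}

\section{The extended PU(2) monopole equations}\label{sec:extended}

Fix $\Upsilon$ and $\mu$ as in Proposition \ref{prop:gap}. We work in the open set where $\mu$ is not an eigenvalue and $\Pi_A$ has ranks $r'$ and $r''$. Equation \eqref{eq:extended} reads
\begin{equation}\label{eq:ext2}
(1-\Pi_A)\,\fT(A,\Phi)=0,
\end{equation}
where the left-hand side is a section of the bundle with fibers $\Ker\Pi_A$. At $b\in K$ the cokernel of its linearization is $\sN_b\cap\Ker\Pi_A=0$. So $K$ consists of regular extended monopoles.

\subsection{Reduction to a local system}
Introduce a row $\xi'$ of $r'$ sections of $\Lambda^+\otimes\fg_E$ and a row $\xi''$ of $r''$ sections of $V^+$, and put $\Psi=(\Phi,\xi',\xi'')$. The parameters are $z=(e',e'',\Gamma',\Gamma'')$. Here $e'$ and $\Gamma'$ are a real column and square matrix of size $r'$, while $e''$ and $\Gamma''$ are complex and of size $r''$. Consider
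\begin{equation}\label{eq:local}
\begin{gathered}
F_A^+=P(\Psi):=\tau\rho^{-1}(\Phi\otimes\Phi^*)_{00}+\xi'e',\\
\sD_A^*\sD_A\Phi-\rho\bigl(F_A^+-P(\Psi)\bigr)\Phi=\xi''e'',\\
\Delta_A\xi'=\xi'\Gamma',\qquad\Delta_A\xi''=\xi''\Gamma'',
\end{gathered}
\end{equation}
with the constraint that the $L^2$ Gram matrices of $\xi'$ and $\xi''$ equal the identity. The constraint takes values in symmetric and Hermitian matrices, respectively.

By the Bochner formula, $\sD_A^*\sD_A-\rho(F_A^+)$ equals $\cov_A^*\cov_A$ plus lower-order covariant terms with coefficients independent of $A$. So these equations have the form \eqref{eq:constrained}. They are invariant under $S^1\times H$, where $H=\mathrm O(r')\times\mathrm U(r'')$ changes the frames $\xi'$ and $\xi''$.

Call an ideal solution \emph{low} if the eigenvalues of $\Gamma'$ and $\Gamma''$ are less than $\mu$. This is an open condition. It says that $\xi=(\xi',\xi'')$ is an orthonormal frame of $\Ran\Pi_A$.

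\begin{lem}\label{lem:reduction}
Forgetting $\xi$ and $z$ is a homeomorphism from the space of low ideal solutions, modulo $H$, onto the space of ideal extended monopoles. The function $\sup|\Psi|$ is continuous on this space. A low solution is regular if and only if the extended monopole is regular, and the smooth structures then agree.
\end{lem}

\begin{proof}
The first two equations in \eqref{eq:local} say that $\fT(A,\Phi)=(\xi'e',\xi''e'')$. So the map is a continuous bijection.

Take a convergent sequence of ideal extended monopoles, with frames $\xi_n$. By Lemma \ref{lem:spectrum}, the $\xi_n$ are uniformly bounded and a subsequence of $(\xi_n,\Gamma_n)$ converges. The limiting sections are linearly independent on some compact set which avoids the ideal points. Since $\fT(A_n,\Phi_n)$ converges on that set, $e_n$ converges. By \eqref{eq:positive} and \eqref{eq:local},
\[
d^*d|\Phi_n|^2+c|\Phi_n|^4\le C(1+|\Phi_n|^2),
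\]
and the maximum principle bounds $\Phi_n$. Thus the inverse map is continuous, and Lemma \ref{lem:compact}(3) gives continuity of $\sup|\Psi|$.

For regularity, linearize the last line of \eqref{eq:local} and the constraint in $(\xi,\Gamma)$ alone. On rows orthogonal to $\Ran\Pi_A$, the map $\dot\xi\mapsto\Delta_A\dot\xi-\dot\xi\Gamma$ is bijective, because the two spectra are separated by $\mu$. Variations of $\Gamma$ give all rows in $\Ran\Pi_A$. Variations of $\xi$ within $\Ran\Pi_A$ give all variations of the Gram matrices. These equations therefore cut out transversely the $H$-bundle of orthonormal frames of $\Ran\Pi_A$ over the space of pairs.

On that bundle, the first two equations differ from $\fT-\xi e=0$ by an invertible triangular transformation. Varying $e$ gives exactly $\Ran\Pi_A$, and what remains is \eqref{eq:ext2}.
\end{proof}

\subsection{The obstruction bundle}

\begin{lem}\label{lem:obstruction}
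The condition
\begin{equation}\label{eq:kernel}
\Ker\sD_A\cap\Ker\Pi_A=0
\end{equation}
holds on $K$ and is open in the space of ideal extended monopoles. Where it holds, $\Xi$ is a smooth vector bundle over each level, of real rank
\[
r'+2\bigl(r''-\operatorname{Index}_{\mathbb C}\sD_A\bigr).
\]
The function $\|\bchi\|_{L^2}$ is continuous.
\end{lem}

\begin{proof}
The condition holds on $K$ by Proposition \ref{prop:gap}. Suppose it fails along a convergent sequence, and choose unit spinors $\eta_n$ in the intersections. By Lemma \ref{lem:reduction}, $F_{A_n}^+$ is uniformly bounded. The Bochner formula then bounds $\eta_n$ in $L^2_{1,A_n}$, and hence in $L^4$. A subsequence converges, locally off the ideal points and in $L^2$, to a unit spinor in $\Ker\sD_A$. By Lemma \ref{lem:spectrum} this spinor lies in $\Ker\Pi_A$. So the condition fails in the limit.

Under \eqref{eq:kernel}, the Fredholm operator
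\begin{equation}\label{eq:quotient}
(1-\Pi_A)(1\oplus\sD_A^*)
\end{equation}
maps onto $\Ker\Pi_A$. It depends smoothly on $A$, and its kernel is $\Xi_A$. The rank of $\Xi$ is therefore its index, which is the stated number.

Finally,
\[
\|\bchi\|_{L^2}^2=|e'|^2+(\sD_A^*\sD_A\Phi,\Phi)_{L^2}=|e'|^2+(\xi''e'',\Phi)_{L^2}.
\]
This is continuous by Lemma \ref{lem:reduction} and bounded convergence.
\end{proof}

\subsection{Completion of the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an $S^1$-invariant open neighborhood $\sU$ of $K$ in the space of extended monopoles on $E_\ell$. Take it small enough that its closure is compact and consists of regular solutions satisfying \eqref{eq:kernel}. Let $U$ be the set of low solutions of \eqref{eq:local} lying over $\sU$.

Apply Theorem \ref{thm:regular} to $U$, with symmetry group $S^1\times H$, and divide by $H$. By Lemma \ref{lem:reduction}, we obtain for each $\Sigma$ an equivariant homeomorphism $\bga_\Sigma$ from a neighborhood $\sO_\Sigma$ of $\sU\times\Sigma$ in $\Gl(\sU,\Sigma)$ onto an open set of regular ideal extended monopoles. It is a level-preserving diffeomorphism on strata. Shrink $\sO_\Sigma$ so that \eqref{eq:kernel} holds on its image, and put
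\[
\bar\sV=\bigcup_\Sigma\bga_\Sigma(\sO_\Sigma).
\]
By \eqref{eq:lowest}, level $\ell$ of $\bar\sV$ is $\sU\times\Sym^\ell(X)$. This proves (1) and (3).

The complex index of $\sD_A$ drops by one when $c_2(E)$ increases by one. Lemma \ref{lem:obstruction} therefore gives the rank and continuity statements in (2). The operator \eqref{eq:quotient} identifies the quotient of the target of $\fS$ by $\Xi_A$ with $\Ker\Pi_A$. So at a monopole, regularity of \eqref{eq:ext2} says that $\Ran D\fS+\Xi_A$ is the whole target. The cokernel of $D\bchi$ is $\Xi_A/(\Xi_A\cap\Ran D\fS)$, which is then isomorphic to the cokernel of $D\fS$. This completes (2).

An ideal monopole is an ideal extended monopole as soon as $\mu$ is not an eigenvalue of $\Delta_A$. By Lemma \ref{lem:spectrum}, this is an open condition on $IM(\ft)$. Hence
\[
\bga_\Sigma\bigl((\bchi\circ\bga_\Sigma)^{-1}(0)\bigr)=\bga_\Sigma(\sO_\Sigma)\cap IM(\ft)
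\]
is open in $IM(\ft)$, and it contains $K\times\Sigma$. This proves (4).
\end{proof}

\end{document}
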